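# Complex singularities of the critical potential at finite $N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Dyson's hierarchical $O(N)$ model has a non-Gaussian fixed point for every $N\ge1$ and every dimension $2<D<4$. The proof needs neither a small parameter nor a computer. The critical potential grows like $(\phi^2)^{D/(D-2)}$ and has infinitely many logarithmic branch points in the complex $\phi^2$ plane. None of them is real, and their number in a disc of radius $r$ is of exact order $r^{D/(D-2)}$. For this model, this proves Meurice's conjecture that the singularities found numerically at $N=\infty$ persist at finite $N$. We also show that the fixed points converge to the known large-$N$ solution. For $D=3$, every disc about the origin of the $\phi^2/N$ plane which is larger than the $N=\infty$ disc of convergence contains of order $N$ branch points.

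## I. Introduction

Calculations with the renormalization group (RG) [1] often replace the local potential by a polynomial. Whether this is legitimate near a non-trivial fixed point depends on the analytic structure of the fixed point potential. Dyson's hierarchical model (HM) [2] is a natural place to examine the question, because its RG transformation acts exactly on the local measure.

Starting from the large-$N$ fixed point equation [3], Meurice [4] calculated long series for the critical potential of two 3-dimensional $O(N)$ models, one of them the HM. The series indicated a finite radius of convergence, about 2.5 in the variable $\phi^2/N$ for the HM. Padé approximants pointed to a pair of conjugate branch points. He conjectured that such singularities are also present at finite $N$, and gave numerical evidence that the potential still grows like $(\phi^2)^3$ there. Complex singularities have also been studied for flow equations in the local potential approximation [5,6]. In that setting there are closed expressions at $N=\infty$, while the singularities at finite $N$ are located numerically.

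A proof of the conjecture meets a preliminary obstacle: for most $N$ and $D$, the fixed point itself has not been shown to exist. It was constructed near $D=4$ by Bleher and Sinai [7], and for large $N$, in a hierarchical setting, by Gawędzki and Kupiainen [8]. For $N=1$, $D=3$, Koch and Wittwer gave computer-assisted proofs [9]. In that case they also showed that the local measure is entire and bounded by $\exp(-\mathrm{const}\,\phi^6)$, and that its Laplace transform has only imaginary zeros [10]. Felder [11] treated the infinitesimal version of the one-component recursion, where the fixed point equation is an ordinary differential equation. For the HM with general $N$ and $2<D<4$, we know only of numerical evidence [12,13]. The lack of an existence proof is pointed out in Ref. [12].

In this article we prove the following for $2<D<4$.

1. For every $N\geq 1$ there is a non-Gaussian fixed point with the Lee–Yang property (Theorem 1). Following Ref. [4], we call it a Heisenberg fixed point (HFP).
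2. Its potential grows like $(\phi^2)^{D/(D-2)}$ and has infinitely many complex branch points, which we count up to constant factors (Theorem 2). The same holds for every non-trivial fixed point with a confining potential.
3. As $N\to\infty$, the potentials converge to the one of Ref. [4], and the number of branch points in a sufficiently large rescaled disc is of order $N$ (Theorem 3).

Two limitations should be kept in mind. First, we only treat the HM. The sharp cut-off model of Ref. [4] has no closed recursion for the potential at finite $N$. Second, we do not prove that the HFP is unique at finite $N$. Theorems 2 and 3 hold for every HFP.

In Section II we define the model. In Section III we construct the HFP by a topological argument in the class of Laguerre entire functions. The invariance of this class under the RG is known [10,14]. The idea of discarding a repelling fixed point in Schauder's theorem goes back to Browder [15].

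In Section IV we show that the local measure is an entire function and bound it. In Section V we count its zeros, which are the singularities of the potential, and draw consequences for polynomial truncations and Padé approximants. These zeros lie in the plane of the field. They should not be confused with the Lee–Yang zeros of Ref. [10], which lie in the plane of the source.

In Section VI we take the large-$N$ limit. We use a first order differential equation for the logarithm of the Laplace transform, a device employed in four dimensions in Ref. [16].

## II. Model

Let $N\ge1$ be an integer and $2<D<4$. We use the conventions of Ref. [4] with $\beta=1$, and set

$$
c=2^{1-2/D},\qquad \lambda=\frac c4,\qquad b=\frac{c}{2-c},\qquad p=\frac D{D-2},\qquad \sigma=\frac D{D+2}.
$$

Then $1<c<\sqrt2$, $c^p=2$, $\lambda^\sigma=1/2$ and $1/(2p)+1/(2\sigma)=1$. The letters $C$ and $\delta$ denote positive constants which may change from line to line.

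The RG transformation acts on $O(N)$ invariant probability measures $\mu$ on $\mathbb R^N$. One draws $\phi_1,\phi_2$ independently from $\mu$ and forms $\phi=\sqrt\lambda\,(\phi_1+\phi_2)$. The law of $\phi$ is then multiplied by $e^{\phi^2/2}$ and normalized. In terms of $Z(J)=\int e^{J\cdot\phi}d\mu$, the fixed point equation reads

$$
Z(J)=\frac{\mathbb E\,Z(\sqrt\lambda\,(J+\xi))^2}{\mathbb E\,Z(\sqrt\lambda\,\xi)^2},\tag{1}
$$

where $\xi$ is a standard Gaussian vector. It holds for complex $J$. Since $Z\ge1$ on $\mathbb R^N$, the denominator is at least 1. If $\mu$ has a density $W$, the equation becomes

$$
W(\phi)=C\,e^{\phi^2/2}\int d^N\eta\;W(\phi/\sqrt c+\eta)\,W(\phi/\sqrt c-\eta).\tag{2}
$$

There are two trivial solutions: the point mass at the origin and the Gaussian $W\propto e^{-b\phi^2/2}$. The critical potential $V$ is defined by

$$
W(\phi)=w(\phi^2),\qquad w(s)=e^{-bs/2-V(s)} .
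$$

The leading order approximation of Ref. [4] is $V(s)\simeq NU^\star(s/N)$, with a function $U^\star$ recalled in Section VI.

We call a fixed point *confining* if it is not the point mass and $Z(J)\le Ce^{\epsilon J^2/2}$ on $\mathbb R^N$ for some $\epsilon<1/b$. This is the case whenever $V(s)\ge\delta s-C$ for $s\geq0$.

The Laguerre class $\mathcal L$ consists of the entire functions

$$
f(t)=Ce^{\alpha t}\prod_j(1+\gamma_jt),\qquad \alpha,\gamma_j\ge0,\quad\sum_j\gamma_j<\infty .\tag{3}
$$

By Laguerre's theorem [17], a locally uniform limit of functions in $\mathcal L$ is in $\mathcal L$ if it does not vanish at 0.

We call a fixed point an *HFP* if $Z(J)=f(J^2)$, where $f\in\mathcal L$ has at least one zero. This is the natural class for the problem. A spin of fixed length has $f\in\mathcal L$, because $Z$ is a Bessel function, and Lemma 1 below shows that its RG flow stays in $\mathcal L$. The fixed point of Ref. [10] is an HFP in this sense.

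## III. The HFP at finite $N$

**Theorem 1.** *For every $N\ge1$ and $2<D<4$ there is an HFP. Every HFP is confining and satisfies $\langle\phi^2\rangle\le AN$, where $A$ depends only on $D$.*

Define the radial heat flow by $(H_\tau f)(J^2)=\mathbb E f((J+\sqrt\tau\,\xi)^2)$. Its generator is $\mathcal D=2t\partial_t^2+N\partial_t$. For $f\in\mathcal L$, the function $J\mapsto f(J^2)$ is convex, so $H_\tau f\ge f$ on $[0,\infty)$. The first lemma is known [14], and we include its short proof.

**Lemma 1.** *If $f$ is given by Eq. (3) and $2\alpha\tau<1$, then $H_\tau f\in\mathcal L$.*

*Proof.* Let $f\in\mathcal L$ be a non-constant polynomial. The zeros of $f$ and $f'$ are negative. For $\mathrm{Im}\,t>0$ we therefore have $\mathrm{Im}(f/f')>0$ and $\mathrm{Im}(tf''/f')\ge0$. Hence $f+\epsilon\mathcal Df$ has no non-real zeros for $\epsilon>0$. Its coefficients are positive, so it lies in $\mathcal L$. So does $H_\tau f=\lim_n(1+\tau\mathcal D/n)^nf$.

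A general $f$ is the limit of the polynomials $C(1+\alpha t/n)^n\prod_{j\le n}(1+\gamma_jt)$. They are bounded by $f(|t|)$, and dominated convergence applies. ∎

Many functions in $\mathcal L$, such as $1+t$, are not Laplace transforms of positive measures. The next lemma shows that positivity is automatic at a fixed point. It is also where $D>2$ enters.

**Lemma 2.** *Let $f\in\mathcal L$ have at least one zero. Suppose that $Z(J)=f(J^2)$ solves Eq. (1) with $\lambda$ replaced by some $\lambda'\ge\lambda$. Then:*

*(a) $\lambda'<1/2$ and $\alpha=0$;*

*(b) $Z$ is the Laplace transform of an $O(N)$ invariant probability measure;*

*(c) $\langle\phi^2\rangle/N=2f'(0)\le A$, where $A$ depends only on $D$.*

*Proof.* (a) If $g\in\mathcal L$ has a zero and $g(0)=1$, then

$$
\frac{g(t/2)^2}{g(t)}=\prod_j\frac{(1+\gamma_jt/2)^2}{1+\gamma_jt}\longrightarrow\infty\qquad(t\to+\infty),
$$

because every factor is at least 1 and one is unbounded. An inequality $g(t)\ge\delta\, g(at)^2$ on $[0,\infty)$ therefore forces $a<1/2$. Equation (1) gives $f(t)\ge\delta f(\lambda't)^2$, so $\lambda'<1/2$.

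Now write $f=e^{\alpha t}g$. The expectation in Eq. (1) is finite only if $4\alpha\lambda'<1$. With $\kappa=(1-4\alpha\lambda')^{-1}$, completing the square gives

$$
e^{\alpha t}g(t)=C\,e^{2\alpha\lambda'\kappa t}\,(H_{\lambda'\kappa}\,g^2)(\lambda'\kappa^2t).
$$

Both $g$ and the last factor are $e^{o(t)}$ as $t\to+\infty$. If $\alpha>0$, it follows that $2\lambda'\kappa=1$ and $g(t)\ge\delta\, g(t/(4\lambda'))^2$. This is impossible, since $1/(4\lambda')>1/2$.

(b) Say that $\epsilon>0$ is admissible if $e^{\epsilon J^2/2}Z(J)$ is the Laplace transform of a positive measure. The value 1 is admissible, since

$$
e^{J^2/2}Z(J)=C\int d^Ny\;Z(\sqrt{\lambda'}y)^2e^{-y^2/2}e^{J\cdot y}.
$$

If $\epsilon$ is admissible and $a=2\lambda'\epsilon$, then $Z(\sqrt{\lambda'}y)^2$ is a positive superposition of the functions $e^{-ay^2/2+y\cdot\phi}$. The average of such a function over $y=J+\xi$ is a positive multiple of

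$$
\exp\Big[-\frac{aJ^2}{2(1+a)}+\frac{J\cdot\phi}{1+a}\Big].
$$

By Eq. (1), the number $a/(1+a)\le2\lambda'\epsilon$ is then admissible. Since $2\lambda'<1$, there are admissible values tending to 0. By Lévy's continuity theorem, $Z(ik)$ is a characteristic function. It is entire, so the corresponding measure has Laplace transform $Z$.

(c) Let $\bar s=\langle\phi^2\rangle=2Nf'(0)$. From $f''(0)\le f'(0)^2$ we get $\langle(\phi^2)^2\rangle=4N(N+2)f''(0)\le3\bar s^2$. Since $c>1$, we can fix $\theta<1$ with $c\theta^2>1$. By the Paley–Zygmund inequality, $\phi^2\ge\theta\bar s$ with probability at least $(1-\theta)^2/3$.

Take independent copies $\phi_1,\phi_2$. Their directions are uniform and independent of their lengths. The cosine of the angle between them exceeds $2\theta-1$ with probability at least $e^{-CN}$. Hence $Q=\lambda'(\phi_1+\phi_2)^2$ is at least $c\theta^2\bar s$ with probability at least $e^{-CN}$, where $C$ depends only on $\theta$. The fixed point property and the convexity of $a\mapsto\ln\mathbb Ee^{aQ}$ give

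$$
\bar s=\frac{\mathbb E\,Qe^{Q/2}}{\mathbb E\,e^{Q/2}}\ \ge\ 2\ln\mathbb E\,e^{Q/2}\ \ge\ c\theta^2\bar s-2CN .
$$

Thus $\bar s\le2CN/(c\theta^2-1)$. ∎

*A compact set of coordinates.* The set

$$
K=\Big\{\gamma_1\ge\gamma_2\ge\dots\ge0,\ \ \sum_j\gamma_j\le1\Big\}
$$

is convex, and it is compact in the product topology. Put

$$
f_\gamma(t)=e^t\prod_j(1+\gamma_jt)e^{-\gamma_jt},\qquad \alpha(\gamma)=1-\sum_j\gamma_j .
$$

Since $\gamma_j\le1/j$, the map $\gamma\mapsto f_\gamma$ is continuous for locally uniform convergence. It is therefore a homeomorphism of $K$ onto $\{f\in\mathcal L:f(0)=f'(0)=1\}$. The Gaussian corresponds to $\gamma=0$.

For $4\alpha(\gamma)\tau<1$, let $G=H_\tau f_\gamma^2$. By Lemma 1 we can define $v>0$ and $\tilde\gamma\in K$ by

$$
v(\gamma,\tau)=G'(0)/G(0),\qquad f_{\tilde\gamma}(t)=G(t/v)/G(0).
$$

For $4\alpha(\gamma)\tau\ge1$ we set $v=\infty$. Note that

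$$
v(\gamma,0)=2<1/\lambda,\qquad v(0,\tau)=2/(1-4\tau)\quad(\tau<1/4).
$$

In particular, $v(0,\tau)=1/\lambda$ exactly at $\tau_G=(1-2\lambda)/4$.

The set $\{4\alpha\tau<1\}$ is open, because $\alpha$ is upper semicontinuous. On this set $v$ and $\tilde\gamma$ are continuous by dominated convergence, using $f_\gamma(t)\le(1+t)^ne^{(1-\gamma_1-\dots-\gamma_n)t}$ for $t\ge0$.

Moreover, $v$ is continuous everywhere as a map into $(0,\infty]$. Indeed, differentiating the heat kernel gives

$$
v=\frac{\langle y^2\rangle}{2N\tau^2}-\frac1{2\tau},
$$

where the average is taken with the weight $f_\gamma(y^2)^2e^{-y^2/(2\tau)}$. As we approach a point with $4\alpha\tau\ge1$, this weight converges locally uniformly to a function which is at least 1 on $\mathbb R^N$. Hence $\langle y^2\rangle\to\infty$.

The next lemma says that the Gaussian is repelling. This is where $D<4$ enters.

**Lemma 3.** *Let $q(\gamma)=\sum_j\gamma_j^2$. If $\gamma\to0$ with $\gamma\ne0$, and $\tau\to\tau_G$, then $q(\tilde\gamma)/q(\gamma)\to2/c^2>1$.*

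*Proof.* For $t\ge0$, the quantity $2(t-\ln f_\gamma)$ lies between 0 and $qt^2$, and equals $qt^2+O(q\gamma_1t^3)$. Hence $(e^{2t}-f_\gamma^2)/q$ tends to $t^2e^{2t}$ and is bounded by it. We integrate against the heat kernel, using $\tau_G<1/4$. Locally uniformly in complex $t$, this gives

$$
G(t)=(H_\tau e^{2t})\,\big[1-q\,(\Pi(t)+o(1))\big],\qquad \Pi=\frac{H_{\tau_G}(t^2e^{2t})}{H_{\tau_G}e^{2t}} .
$$

Here $\Pi(J^2)$ is the mean of $(y^2)^2$ for a Gaussian vector $y$ centered at $J/(1-4\tau_G)=J/(2\lambda)$. It is thus a quadratic polynomial in $t$ with leading coefficient $(2\lambda)^{-4}$.

Since $\ln H_\tau e^{2t}$ is linear in $t$, the coefficient of $t^2$ in $\ln G$ is $-q\,((2\lambda)^{-4}+o(1))$. By definition of $\tilde\gamma$, this coefficient is also $-v^2q(\tilde\gamma)/2$. As $v\to1/\lambda$, the ratio $q(\tilde\gamma)/q(\gamma)$ tends to $1/(8\lambda^2)=2/c^2$. ∎

*Proof of Theorem 1.* Let $K_\epsilon=\{\gamma\in K:\gamma_1\ge\epsilon\}$. Define a continuous retraction $\pi_\epsilon:K\to K_\epsilon$ by

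$$
\pi_\epsilon(\gamma)=(1-\theta)\gamma+\theta\,(1,0,0,\dots),
$$

where $\theta\in[0,\epsilon]$ is the smallest value for which the result lies in $K_\epsilon$. Then $q(\pi_\epsilon\gamma)\ge(1-\epsilon)^2q(\gamma)$.

Let $\omega(v)\in[0,1]$ be continuous, equal to 1 for $v\le1/\lambda$ and to 0 for $v\ge2/\lambda$. Put $\tau_1=A+1$ and consider the map

$$
(\gamma,\tau)\longmapsto\Big(\pi_\epsilon\big(\omega(v)\tilde\gamma\big),\ \big[\tau+1/\lambda-\min(v,2/\lambda)\big]_0^{\tau_1}\Big).
$$

The bracket denotes the nearest point of $[0,\tau_1]$, and $\omega(v)\tilde\gamma$ means 0 when $v=\infty$. This is a continuous map of the compact convex set $K_\epsilon\times[0,\tau_1]$ into itself. By the Schauder–Tychonoff theorem it has a fixed point.

At a fixed point $\tau\ne0$, because $v(\gamma,0)<1/\lambda$. So either $0<\tau<\tau_1$ and $v=1/\lambda$, or $\tau=\tau_1$ and $v\le1/\lambda$. In both cases $\omega=1$ and $\gamma=\pi_\epsilon(\tilde\gamma)$.

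We claim that $\tilde\gamma\in K_\epsilon$ if $\epsilon$ is small. Otherwise there are fixed points with $\gamma_1=\epsilon\to0$. Any limit $\tau$ of their second coordinates satisfies $v(0,\tau)\le1/\lambda$, so $\tau\le\tau_G<\tau_1$. Hence eventually $v=1/\lambda$, and the second coordinates tend to $\tau_G$. The inequality $q(\gamma)\ge(1-\epsilon)^2q(\tilde\gamma)$ now contradicts Lemma 3.

For small $\epsilon$ we therefore have $\gamma=\tilde\gamma\ne0$. Put $\lambda'=1/v\ge\lambda$. The function $f(t)=f_\gamma(\tau t/\lambda')$ satisfies the hypotheses of Lemma 2, so $4\tau<2\tau/\lambda'\le A$. This excludes $\tau=\tau_1$. Hence $\lambda'=\lambda$, and Lemma 2(b) provides the measure. The last sentence of the theorem follows from Lemma 2(a) and (c). ∎

## IV. Bounds on the critical potential

We now show that $Z$ decays rapidly in imaginary directions, so that $W$ is entire. We keep track of $N$ for use in Section VI. For $y,k\in\mathbb R^N$ put $\rho_k(y)=|Z(y+ik)|/Z(y)\le1$. Consider two conditions on a fixed point.

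**(A)** $Z(J)\le\exp(C_0N+\epsilon_0J^2/2)$ on $\mathbb R^N$, with $0<\epsilon_0<1/b$.

**(B)** For every $L$ there are $\kappa,\delta>0$ such that $\rho_k(y)\le e^{-\delta N}$ whenever $y^2\le LN$ and $\kappa N\le k^2\le\kappa N/\lambda$.

Every confining fixed point satisfies both. For (B), note that $\rho_k(y)$ is the modulus of the characteristic function of $e^{y\cdot\phi}d\mu/Z(y)$. This measure has a positive definite covariance. Hence $\rho_k(y)^2\le1-\delta k^2+C(k^2)^2$, uniformly for $y$ in a compact set.

**Lemma 4.** *Under (A) and (B), the measure $\mu$ has a density $W$ which extends to an entire function on $\mathbb C^N$. For real $J$ and complex $\phi$,*

$$
\ln Z(J)\le CN\big[1+(J^2/N)^\sigma\big],\tag{4}
$$

$$
\ln|W(\phi)|\le CN\big[1+(|\mathrm{Im}\,\phi|^2/N)^p\big].\tag{5}
$$

*The constants depend only on $D$ and on the constants in (A) and (B).*

*Proof.* We use the Gaussian integral

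$$
\mathbb E\,e^{\epsilon\lambda(J+\xi)^2}=(1-2\lambda\epsilon)^{-N/2}e^{m(\epsilon)J^2/2},\qquad m(\epsilon)=\frac{2\lambda\epsilon}{1-2\lambda\epsilon}.\tag{6}
$$

Note that $1/m(\epsilon)-b=(1/\epsilon-b)/(2\lambda)$. Inserting (A) repeatedly in Eq. (1) gives $Z\le\exp(C_nN+\epsilon_nJ^2/2)$, with $\epsilon_{n+1}=m(\epsilon_n)$ and $C_{n+1}\le2C_n+C$. Thus $\epsilon_n=O((2\lambda)^n)$ and $C_n=O(2^n)$. Taking the least $n\geq0$ with $\lambda^nJ^2\le N$ proves Eq. (4).

Next, introduce the averaging operator

$$
(Pg)(y)=\frac{\mathbb E\,Z(Y)^2g(Y)}{\mathbb E\,Z(Y)^2},\qquad Y=\sqrt\lambda\,(y+\xi).
$$

Taking absolute values in Eq. (1) gives

$$
\rho_k\le P\big(\rho_{\sqrt\lambda k}^{\,2}\big).\tag{7}
$$

Let $\theta_0=1/(2b)$. Since $m(\theta_0)<\theta_0$, there is an $\epsilon>0$ with $m(\theta_0+\epsilon)\le\theta_0$. By Eq. (4), $Z(Y)^2\le e^{CN+\epsilon Y^2}$. The denominator in $P$ is at least 1. Equation (6) therefore yields a constant $B>0$ such that

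$$
P(e^{\theta Y^2})(y)\le e^{\theta(BN+y^2)/2}\tag{8}
$$

for $\theta=\theta_0$. By Jensen's inequality, Eq. (8) then holds for all $0<\theta\le\theta_0$ with the same $B$.

Apply (B) with $L=2B$ and take $\theta=\min(\theta_0,\delta/B)$. We claim that, for all $y$ and $n\ge0$,

$$
\rho_k(y)\le e^{\theta[y^2-(2^n+1)BN]/2}\qquad\text{if}\quad\kappa N\le\lambda^nk^2\le\kappa N/\lambda .
$$

For $n=0$ this follows from (B) when $y^2\le2BN$, and from $\rho_k\le1$ otherwise. Equations (7) and (8) give the step from $n$ to $n+1$. Setting $y=0$ and using $2^n=\lambda^{-n\sigma}$, we obtain

$$
\ln|Z(ik)|\le CN-\delta N(k^2/N)^\sigma\qquad(k\in\mathbb R^N).
$$

Since $2\sigma>1$, the function $W(\phi)=(2\pi)^{-N}\int Z(ik)e^{-ik\cdot\phi}d^Nk$ is entire. Young's inequality gives

$$
|k|\,|\mathrm{Im}\,\phi|\le\tfrac12\delta N(k^2/N)^\sigma+CN(|\mathrm{Im}\,\phi|^2/N)^p .
$$

The remaining integral of $\exp[-\frac12\delta N(k^2/N)^\sigma]$ over $\mathbb R^N$ is at most $e^{CN}$. This proves Eq. (5). ∎

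By $O(N)$ invariance, $W(\phi)=w(\phi^2)$ with $w$ entire. Equation (2) extends to complex $\phi$ by Plancherel's formula.

**Lemma 5.** *For a confining fixed point, $w(s)>0$ for all real $s$, and $\delta s^p\le V(s)\le Cs^p$ for large positive $s$.*

*Proof.* On $\mathbb R^N$, $W$ is non-negative and analytic, hence positive almost everywhere. By Eq. (2) it is positive everywhere. For imaginary fields we use that $W$ is even and real. Equation (2) becomes

$$
w(-cy^2)=Ce^{-cy^2/2}\int d^N\eta\;|W(\eta+iy)|^2>0 .\tag{9}
$$

Equation (4) and Chernoff's bound give $\mu(|\phi|\ge r)\le Ce^{-\delta r^{2p}}$. In Eq. (2), one of the two arguments has length at least $|\phi|/\sqrt c$, and $W$ is bounded on $\mathbb R^N$. Hence $W(\phi)\le C\exp(\phi^2/2-\delta|\phi|^{2p})$. This is the lower bound on $V$.

For the upper bound, let $r_{n+1}=\sqrt c\,(r_n-1)$ with $r_0$ large, so that $r_n\ge\delta c^{n/2}$. Let $m_n>0$ be the minimum of $W$ on $|\phi|\le r_n$. Restricting Eq. (2) to $|\eta|\le1$ gives $m_{n+1}\ge\delta m_n^2$. Hence $-\ln m_n\le C2^n=Cc^{np}$. ∎

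## V. Singularities and Padé approximants of $V$

Let $s_j$ be the zeros of $w$, repeated according to multiplicity, and let $n(r)$ be their number in $|s|\le r$. They are logarithmic branch points of $V$, and $V$ has no other singularities.

**Theorem 2.** *Let $N\ge1$ and $2<D<4$. For every confining fixed point, and in particular for every HFP, the following hold.*

*(a) No $s_j$ is real. For large $r$, both $V(r)$ and $n(r)$ lie between $\delta r^p$ and $Cr^p$.*

*(b) The series $V(s)=\sum_nV_ns^n$ has the finite radius of convergence $R=\min_j|s_j|$, and*

$$
V_n=\frac1n\sum_js_j^{-n}\qquad(n>p).\tag{10}
$$

*(c) The sets $\{n:V_n>0\}$ and $\{n:V_n<0\}$ both have positive lower density.*

Here and in Section VI we use a standard compactness theorem (Ref. [18], Theorems 3.2.12 and 3.2.13).

**(S)** Let $h_j$ be subharmonic on $\mathbb C$ and locally uniformly bounded above. Suppose that they do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $h$. Along this subsequence, the measures $\Delta h_j$ converge weakly to $\Delta h$, and $h_j\to h$ in $L^1$ on every line segment. Moreover $\limsup_j\max_E(h_j+g)\le\max_E(h+g)$ for $E$ compact and $g$ continuous.

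*Proof.* (a) Lemma 5 gives the statements about real zeros and about $V$. Equation (5) gives $\ln|w(s)|\le C(1+|s|^p)$, so $n(r)\le Cr^p$ by Jensen's formula.

It remains to bound $n(r)$ from below. The growth estimates alone cannot do this when $p$ is an integer, which is the case for $D=3$. For instance, $e^{-s^3}$ satisfies them and has no zeros. The additional information comes from Eq. (9).

Suppose that $n(r_j)/r_j^p\to0$ for some sequence $r_j\to\infty$. Choose $\ell_j\to\infty$ such that $r_j/\ell_j\to\infty$ and $n(r_j)/\ell_j^p\to0$. Put

$$
h_j(s)=\ell_j^{-p}\ln|w(\ell_js)| .
$$

Since $h_j(0)\to0$, (S) provides a limit $h$. The measures $\Delta h_j$ tend to zero on compact sets, so $h$ is harmonic on $\mathbb C$. It satisfies $h(0)=0$ and $h(s)\le C|s|^p$ for all $s$.

Write $h=\mathrm{Re}\sum_{n\geq1} a_ns^n$. The Borel–Carathéodory inequality gives $|a_n|r^n\le Cr^p$ for every $r>0$. Hence $a_n=0$ unless $n=p$.

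By Lemma 5 and the Phragmén–Lindelöf principle [17], $\ln|w(s)|\le-\delta|s|^p$ for large $s$ in a narrow sector around the positive axis. So $h<0$ on that axis. Also $h(\bar s)=h(s)$. It follows that $p$ is an integer and

$$
h(s)=-a\,\mathrm{Re}\,s^p,\qquad a>0 .
$$

Now $|W|^2$ is at most its average over a unit ball of $\mathbb C^N$. Bounding this average with Eq. (9), we find, for every $\zeta\in\mathbb C$,

$$
|w(\zeta^2)|^2\le C\max_{0\le y\le|\mathrm{Im}\,\zeta|+1}e^{cy^2/2}\,w(-cy^2).
$$

Replace $\zeta$ by $\sqrt{\ell_j}\,\zeta$, take logarithms and divide by $\ell_j^p$. The factor $e^{cy^2/2}$ drops out because $p>1$. By (S),

$$
2h(\zeta^2)\le\max_{0\le y\le|\mathrm{Im}\,\zeta|}h(-cy^2)\le ac^p|\mathrm{Im}\,\zeta|^{2p}=2a\,|\mathrm{Im}\,\zeta|^{2p}.
$$

This holds almost everywhere, and then everywhere by continuity. At $\zeta=e^{i\pi/(2p)}$ it reads $1\le\sin^{2p}(\pi/(2p))$, which is false. This proves (a).

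(b) By Hadamard's theorem, $w$ is a product of Weierstrass factors of genus $\lfloor p\rfloor$, times the exponential of a polynomial of degree at most $p$. Taking the logarithm gives Eq. (10). The radius of convergence is the distance to the nearest zero.

(c) By Eq. (10), $nR^nV_n=d_n+o(1)$, where $d_n=\sum_{|s_j|=R}(R/s_j)^n$ is real and bounded. The Cesàro mean of $d_n$ is zero, because no $s_j$ equals $R$. The Cesàro mean of $d_n^2$ is at least 1. Hence the averages of the positive part and of the negative part of $d_n$ stay bounded away from zero. For small $\delta$, each of the inequalities $d_n>\delta$ and $d_n<-\delta$ therefore holds on a set of positive lower density. ∎

Part (c) shows that a positive fraction of the polynomial truncations of $V$ are unbounded below. The ill-defined functional integrals observed at $N=\infty$ in Ref. [4] thus occur at every $N$.

Rational approximation behaves better. The derivative $V'=-w'/w-b/2$ is meromorphic in the whole plane and analytic at 0. For any such function, the Nuttall–Pommerenke theorem [19] states that Padé approximants $[M/L]$ with $M/L\to1$ converge in planar measure on compact sets. For $D=3$ this applies to the sequence $[L+2/L]$ for $V'$, the counterpart of the sequence $[L+3/L]$ used for the potential in Ref. [4].

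## VI. The large-$N$ limit

Let $\Lambda=2/c$ and $b_m=b\Lambda^m$, so that $b_1=b+1$. Define

$$
F(z)=x_0+\sum_{m\ge1}2^{m-1}\Big(\frac1{b_m}-\frac1{z+b_m}\Big),\qquad x_0=\frac c{2b(c-1)} .
$$

The sum converges because $\Lambda^2>2$. For $D=3$, its Taylor series is the function $F^\star_{HM}$ of Ref. [4]. It satisfies

$$
F(z)=cF(z/\Lambda)-\frac1{z+b_1}.\tag{11}
$$

It is the only solution analytic at 0, since $c\ne\Lambda^l$ for all integers $l\ge0$.

On $(-b_1,\infty)$, $F$ is concave, has a positive derivative and takes every real value. The large-$N$ potential is defined on the real line by $F(2U^{\star\prime}(x))=x$. We denote by $R_\infty$ the radius of convergence of its expansion at $x=0$. We denote by $x_1$ the unique positive solution of $x\,(b+2U^{\star\prime}(x))=1$.

The next lemma proves the existence of the branch points inferred numerically in Ref. [4].

**Lemma 6.** *$R_\infty$ is finite. The singularities of $U^\star$ on $|x|=R_\infty$ are non-real algebraic branch points, in conjugate pairs. For $D=3$, $x_1<1\le R_\infty$.*

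*Proof.* Put $z(x)=2U^{\star\prime}(x)$. If $z$ were entire, the identity $F(z(x))=x$ would make it injective, hence affine. Then $F$ would be affine, which it is not.

As $n\to\infty$, $c^{-n}F(\Lambda^nz)$ tends to the sum in the definition of $F$, extended to all $m\in\mathbb Z$. This limit is a non-zero meromorphic function on $\mathbb C\setminus\{0\}$. Choose a circle $|z|=r$ free of its zeros and poles. Then $|F|\to\infty$ uniformly on the circles $|z|=\Lambda^nr$. Hence $z(x)$ is bounded on $|x|<R_\infty$.

At a boundary point $x_s$, the cluster set of $z(x)$ is connected and lies in the discrete set $F^{-1}(x_s)$. So $z(x)$ has a limit $z_s$. The point $x_s$ is regular if $F'(z_s)\ne0$, and is an algebraic branch point otherwise. Since $U^\star$ is real and analytic on the real line, the singular points are non-real and come in conjugate pairs.

Now let $D=3$. We have $F'(z)=\sum_m2^{m-1}(z+b_m)^{-2}\ne0$ for $\mathrm{Re}\,z>-b_1$, because off the real axis all terms have imaginary parts of the same sign. As $x$ moves radially from 0 to a singular point, $z(x)$ must therefore reach the line $z=-b_1+iy$. On this line, for $y>0$,

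$$
\mathrm{Im}\,F=\sum_{m\ge1}\frac{2^{m-1}y}{y^2+(b_m-b_1)^2}.
$$

For $y\le1$, the first term is at least 1. For $1\le y\le2$, each of the first two terms is at least $1/2$, since $(b_2-b_1)^2=2^{4/3}<3$. For $y\ge2$, we compare the $m$th term with an integral over $2^{m-1}\le\nu<2^m$. With $b_1=2.702\ldots$, the sum is at least

$$
\int_1^\infty\frac{y\,d\nu}{y^2+b_1^2(\nu^{2/3}-1)^2}\ \ge\ \frac32\int_0^\infty\frac{y\sqrt s\,ds}{y^2+b_1^2s^2}=\frac{3\pi\sqrt y}{(2b_1)^{3/2}}>1 .
$$

Hence $R_\infty\ge1$.

Finally, $x_1\ge1$ would imply $z(x_1)=1/x_1-b\le1-b$. By concavity we would then have $x_1\le x_0-(b-1)F'(0)$. But $x_0<1.43$, $b-1>0.7$ and $F'(0)=1/(2b^2(c-1))>0.66$, so the right side is less than 1. ∎

We now connect these singularities with those at finite $N$.

**Theorem 3.** *Let $2<D<4$. For each $N$ choose any HFP, with potential $V^{(N)}$, counting function $n_N$ and radius of convergence $R_N$.*

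*(a) $N^{-1}V^{(N)}(Nx)\to U^\star(x)+\mathrm{const}$ in $L^1$ on every compact interval of $(x_1,\infty)$.*

*(b) For every $r>\max(R_\infty,x_1)$,*

$$
0<\liminf_{N\to\infty}\frac{n_N(Nr)}N\le\limsup_{N\to\infty}\frac{n_N(Nr)}N<\infty .
$$

*For $D=3$ this holds for every $r>R_\infty$. In particular, $\limsup_N R_N/N\le R_\infty$.*

*Proof. Step 1: compactness.* Let $Z(J)=f(J^2)$ be the chosen HFP. We interpolate one RG step by $f_\tau=H_\tau[f(\lambda\,\cdot)^2]$, with $0\le\tau\le1$. The function $f_\tau(J^2)$ is the Laplace transform of the law of $\sqrt\lambda(\phi_1+\phi_2)$ weighted by $e^{\tau\phi^2/2}$. Moreover $f_\tau$ lies in $\mathcal L$, is not constant and has $\alpha=0$. In terms of its parameters $\gamma_j$, put

$$
u_N(t,\tau)=\frac{2f_\tau'(Nt)}{f_\tau(Nt)}=\sum_j\frac{2\gamma_j}{1+N\gamma_jt},\qquad u_N(t)=u_N(t,1).
$$

Then $u_N(t,0)=2\lambda u_N(\lambda t)$. From now on primes denote $t$ derivatives. The sum representation gives, for $t>0$ and $n\ge1$,

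$$
u_N'<0,\qquad t^{n-1}|\partial_t^nu_N|\le n!\,|u_N'| .\tag{12}
$$

The mean of $\phi^2/N$ in a source with $J^2=Nt$ is $X_N=tu_N^2+u_N+2tu_N'/N$. The heat equation for $f_\tau$ gives

$$
\partial_\tau u_N=X_N'=u_N^2+(2tu_N+1)u_N'+\frac2N(tu_N')' .\tag{13}
$$

At $t=0$, $u_N=\langle\phi^2\rangle/N$ increases with $\tau$. Theorem 1 therefore gives $|u_N|\le A$ for $\mathrm{Re}\,t\ge0$. Equation (13) at $t=0$ reads

$$
0\le\partial_\tau u_N=u_N^2+(1+2/N)u_N'\le u_N^2 .
$$

The first inequality gives $|u_N'|\le A^2$ at $t=0$, hence for all $t\ge0$. The second integrates to $1/u_N(0)\ge1/(2\lambda u_N(0))-1$, that is, $u_N(0)\ge1/b$.

By these bounds and Eqs. (12) and (13), the $u_N$ are equicontinuous on compact subsets of $[0,\infty)\times[0,1]$. Let $u$ be a subsequential limit. For $t>0$ it is analytic in $t$, and all $t$ derivatives converge. The function $u(t)$ is positive, because it is non-negative, non-increasing, analytic and $u(0)\ge1/b$. Finally, $u$ solves Eq. (13) without the last term.

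*Step 2: the limiting recursion.* Along the characteristics $dt/d\tau=-(2tu+1)$, we have $d(1/u)/d\tau=-1$, and $X=tu^2+u$ is constant. Follow a characteristic backward from $(t,1)$ to $(\hat t,0)$, and put $T(t)=\lambda\hat t>0$. With $z(t)=1/u(t)-b$ and $X(t)=tu(t)^2+u(t)$, these two facts become

$$
z(T(t))=\frac{z(t)}\Lambda,\qquad X(t)=cX(T(t))-\frac1{z(t)+b_1}.\tag{14}
$$

Under iteration of $T$, we thus have $z\to0$ and $X\to x_0$. Since $t=(X-u)/u^2$, the iterates converge to

$$
t_0=b^2x_0-b=\frac c{2(c-1)}>0 .
$$

Hence $T(t_0)=t_0$ and $z(t_0)=0$.

*Step 3: the limit is not Gaussian.* Suppose that $u(t)$ is constant. Then $u(t)=1/b$. The characteristics and analyticity give $u(t,\tau)=1/(b+1-\tau)$, and Eq. (14) gives $T(t)=t_0+(t-t_0)/c$.

Define $T_N$ in the same way as $T$, using $dt/d\tau=-(2tu_N+1)$. Then $T_N\to T$ locally uniformly. For large $N$, $T_N$ therefore has a fixed point $t_N\in[t_0/2,2t_0]$. Differentiate Eq. (13) with respect to $t$. Along the curve ending at $(t_N,1)$,

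$$
\frac{d}{d\tau}\ln|u_N'|=4u_N+2tu_N'+\frac2N\,\frac{(tu_N')''}{u_N'} .
$$

By Eq. (12), the last term is at most $20/(Nt)$ in absolute value, however small $u_N'$ is. The second term tends to zero.

At $\tau=0$ the value of $u_N'$ on this curve is $2\lambda^2u_N'(t_N)$. At $\tau=1$ it is $u_N'(t_N)\neq0$. Integrating over $\tau$ and letting $N\to\infty$, we get

$$
\frac1{2\lambda^2}=\Big(\frac{b+1}b\Big)^4=\frac1{(2\lambda)^4}.
$$

This means $c^2=2$, contrary to $D<4$.

*Step 4: identification of the limit.* The bound $t|u''|\le2|u'|$ survives in the limit. Since $u$ is not constant, it implies $u'<0$ for all $t>0$. Near $t_0$, $X$ is therefore an analytic function of $z$. By Eq. (14) this function solves Eq. (11), so it equals $F$. By analyticity,

$$
tu(t)^2+u(t)=X(t)=F\big(1/u(t)-b\big)\qquad(t>0).\tag{15}
$$

Together with $u(t_0)=1/b$, this determines $u$, so the whole sequence $u_N$ converges. Equation (15) also shows that $X(t)$ increases from $x_1$ to $\infty$, with $X'>0$.

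*Step 5: conditions (A) and (B) hold uniformly for large $N$.* We have

$$
N^{-1}\ln Z(J)=\frac12\int_0^{J^2/N}u_N(t)\,dt .
$$

Since $u_N\le A$, $u_N$ is decreasing and $u_N(2t_0)\to u(2t_0)<1/b$, condition (A) follows.

For (B), the Cauchy–Schwarz inequality gives

$$
|1+\gamma(y+ik)^2|^2\le(1+\gamma y^2)^2-2\gamma k^2(1-\gamma y^2)+\gamma^2(k^2)^2 .
$$

We multiply over the zeros of $f$ and use $\sum_j\gamma_j^2=|u_N'(0)|/(2N)$. The result is

$$
2\ln\rho_k(y)\le-\chi_N(y^2/N)\,k^2+\frac{A^2(k^2)^2}{2N},\qquad\chi_N=u_N+2tu_N' .
$$

Because $|tu_N'|\le A^2t$, the functions $\chi_N$ converge uniformly on $[0,L]$. Their limit $\chi$ is positive there, since $\chi(0)=u(0)$ and $u\chi=X'-u'>0$ for $t>0$. So (B) holds with constants independent of $N$.

*Step 6: proof of (a).* By Lemma 4, the subharmonic functions $\psi_N(x)=N^{-1}\ln|w(Nx)|$ satisfy $\psi_N\le C(1+|x|^p)$ on $\mathbb C$, uniformly for large $N$. Integrating over the direction of $\phi$ at fixed $x=\phi^2/N$, we can write, for $J^2=Nt>0$,

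$$
Z(J)=\int_0^\infty dx\;e^{N[\psi_N(x)+S_N(x,t)]}.\tag{16}
$$

Laplace's method, applied to the component $\sqrt N\,m$ of $\phi$ along $J$, shows that locally uniformly in $x>0$

$$
S_N\to S(x,t)=\max_{m^2<x}\Big[m\sqrt t+\tfrac12\ln\big(2\pi e\,(x-m^2)\big)\Big].
$$

Under the weight in Eq. (16), $x$ has mean $X_N\to X(t)$. Its second moment is $\Delta_J(ZX_N)/(NZ)=X_N^2+O(1/N)$. Hence any interval around $X(t)$ carries a fraction $1-o(1)$ of the integral. In particular, $\psi_N$ cannot tend to $-\infty$ along any subsequence. By (S), every subsequence has a further subsequence with a subharmonic limit $\psi$.

Let $g(t)=\frac12\int_0^tu$ be the limit of $N^{-1}\ln Z$. Apply the upper bound in (S) to shrinking intervals around $X(t)$. Since $\psi$ is upper semicontinuous, we get

$$
\psi(X(t))+S(X(t),t)\ge g(t).
$$

Conversely, Eq. (16) and the $L^1$ convergence on segments give $\psi(x)+S(x,t)\le g(t)$ for almost all $x>0$. This holds simultaneously for all rational $t>0$, and then for all $t>0$ by continuity. So $\psi$ agrees almost everywhere on $(x_1,\infty)$ with the smooth function $\psi_*$ defined by

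$$
\psi_*(X(t))=g(t)-S(X(t),t).
$$

At $x=X(t)$, the maximum in $S$ is attained at $m=u\sqrt t$, where $x-m^2=u$. There $\partial_tS=u/2=g'$ and $\partial_xS=1/(2u)$. With Eq. (15), this gives

$$
\frac{d\psi_*}{dx}=-\frac1{2u}=-\frac b2-\frac{dU^\star}{dx}.
$$

Since $\psi_*$ does not depend on the subsequence, this proves (a).

*Step 7: proof of (b).* The measure $\Delta\psi_N/(2\pi)$ gives mass $1/N$ to each zero of $w(Nx)$. The upper bound therefore follows from (S).

Suppose that $n_N(Nr)/N\to0$ along a subsequence, with $r>x_1$. A corresponding limit $\psi$ is harmonic in $|x|<r$. Its restriction to the real diameter thus extends holomorphically to this disc. On $(x_1,r)$ it equals $-U^\star(x)-bx/2$, up to a constant. Hence $U^\star$ is holomorphic in $|x|<r$, so $r\le R_\infty$. This proves the lower bound. The statement for $D=3$ follows from Lemma 6. ∎

## VII. Conclusions

The hierarchical $O(N)$ model has a non-Gaussian fixed point for all $N\ge1$ and $2<D<4$, and the expansion of its potential always has a finite radius of convergence. In three dimensions, the potential grows like $(\phi^2)^3$ and has of order $r^3$ branch points in $|\phi^2|\le r$. Both finite-$N$ expectations of Ref. [4] are thus established for this model.

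The large-$N$ limit does change the nature of the singularities. At finite $N$ they are logarithmic and come from the zeros of an entire local measure. At $N=\infty$ the nearest ones are algebraic, and any disc about the origin that contains them holds of order $N$ zeros when $D=3$.

Several questions remain open. We have not shown that the HFP is unique at finite $N$, or that it has exactly one unstable direction. For $D=3$ we have proved $\limsup R_N/N\le R_\infty$, but not equality, which would require excluding zeros from the smaller discs. Finally, the proofs rely on the exact locality of the hierarchical recursion and do not extend as they stand to models with nearest neighbor interactions.
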